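\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{notat}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\bdim}{\overline{\dim}\,}

\begin{document}

\title{Incommensurable continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare continued fraction algorithms whose Fuchsian groups are unrelated, and find them independent in the way that the bases $2$ and $3$ are. We prove the analogue of Host's theorem: almost every point, for an ergodic measure of positive dimension of one algorithm, is normal for the other. Beyond a moment condition, nothing is assumed about the digits. The same theorem gives normality for the regular continued fraction almost everywhere for every ergodic $\times b$-invariant measure of positive entropy, and for irrational M\"obius images of Gauss-invariant measures. We also prove the analogue of Furstenberg's intersection conjecture: invariant sets of bounded type for the two algorithms meet transversely in every relative position.
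\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

{\em What does one continued fraction expansion of a real number reveal about another?} If the Fuchsian groups behind the two algorithms are commensurable, it reveals a great deal. Arnoux and Schmidt \cite{AS} realized the Rosen algorithm \cite{R} and the Veech algorithm \cite{AH} of the same index as cross-sections of a single geodesic flow. They concluded that, up to a conjugacy, almost every number has infinitely many approximants common to the two. Most pairs of algorithms are not of this kind. The regular continued fraction and the Rosen fraction of index five are an example.

For such pairs the model is that of integer bases, where commensurability corresponds to multiplicative dependence. Two theorems express the independence of the bases $2$ and $3$. Host \cite{Ho} showed that almost every point, for an ergodic $\times 2$-invariant measure of positive entropy, is normal in base $3$. Shmerkin \cite{Shm} and Wu \cite{W} proved Furstenberg's conjecture \cite{F} that closed invariant sets for the two bases meet transversely. We prove both statements for continued fractions.

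\begin{rem}
Hochman and Shmerkin \cite{HS} extended Host's theorem to many measures, Gauss-invariant ones among them, but the normality they obtain is in an integer or Pisot base. In the opposite direction, Einsiedler, Fishman and Shapira \cite{EFS} showed that almost every point, for an ergodic $\times b$-invariant measure of positive entropy, has every finite pattern in its continued fraction. Shi \cite{Shi} identified the limits of averaged translates of such measures, up to escape of mass.

Building on the work of Benoist and Quint \cite{BQ}, Simmons and Weiss \cite{SW} obtained continued fraction normality when the digits are independent. They also treated irrational M\"obius images of Bernoulli measures on numbers with bounded partial quotients. Prohaska and Sert \cite{PS} handled Markov digits, and effective results for independent digits are in \cite{BH,BHZ}. We know of no earlier normality theorem of this kind for arbitrary ergodic measures, and of no intersection theorem for two continued fraction algorithms.
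\end{rem}

\begin{notat}
The group $G=\PSL(2,\R)$ acts on the upper half-plane, with base point $o=i$, and on $\PP=\R\cup\{\infty\}$. For a lattice $\Gamma\subset G$, the geodesic flow on $X=\Gamma\backslash G$ is right multiplication by $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. A subgroup of $G$ is {\em defined over a number field} if the entries of all its elements lie in one real number field. We write $\hgt(A)$ for the Weil height of a matrix $A$ over that field, and $\bdim$ for upper box dimension. The Hecke group of index $q$ is $H_q$, so that $H_3=\PSL(2,\Z)$.
\end{notat}

\begin{defin}[Normal numbers]
A point $x\in\PP$ is {\em $\Gamma$-normal} if the geodesic rays ending at $x$ equidistribute in $\Gamma\backslash G$ for the Haar probability measure.
\end{defin}

This is the form of normality that does not depend on the choice of a cross-section. An $H_3$-normal number is normal for the regular continued fraction in the usual sense \cite{SW}.

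\begin{defin}[Admissible measures]
Let $f$ be a {\em piecewise M\"obius map} of a bounded interval. That is, $f$ is given by matrices $M_i\in G$ on the intervals $I_i$ of a countable partition. Suppose that the group $\Gamma_f$ generated by the $M_i$ is defined over a number field. An ergodic $f$-invariant probability measure $\mu$ is {\em admissible} if
\[
\sum_i\mu(I_i)\log\hgt(M_i)<\infty,\qquad \int\log|f'|\,d\mu>0,
\]
and $\mu$ has positive dimension. The last condition means that, for some $\kappa>0$ and almost every $x$, one has $\mu([x-r,x+r])\le r^\kappa$ for all small $r$.
\end{defin}

\begin{defin}[Independent groups]
A group $\Lambda\subset G$ is {\em independent} of the lattice $\Gamma$ if $\Gamma\cap g\Lambda g^{-1}$ is elementary for every $g\in G$.
\end{defin}

\begin{thm}\label{t:normal}
Let $\mu$ be an admissible measure for $f$, let $\Gamma$ be a lattice defined over a number field, and let $g\in G$. Suppose that one of the following holds.
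\begin{enumerate}
\item $\Gamma_f$ is independent of $\Gamma$.
\item $\Gamma_f\subset\Gamma=\PSL(2,\Z)$, and $g$ is not proportional to a rational matrix.
\end{enumerate}
Then $g\cdot x$ is $\Gamma$-normal for $\mu$-almost every $x$.
\end{thm}

The second theorem concerns invariant sets. It is convenient to describe these without reference to an algorithm.

\begin{defin}[Stable sets]
A set $E\subset\PP$ is {\em $\Gamma$-stable} if it has the following two properties.
\begin{enumerate}
\item The rays $[o,x)$ with $x\in E$ stay within a bounded distance of $\Gamma o$.
\item For each $R$ there is a finite set $\Phi\subset G$ such that $\gamma^{-1}\cdot x\in\Phi\cdot E$ whenever $x\in E$, $\gamma\in\Gamma$ and $\gamma o$ is within $R$ of $[o,x)$.
\end{enumerate}
\end{defin}

An invariant set of a continued fraction map is stable if its partial quotients are bounded; see Lemma~\ref{l:stable}.

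\begin{thm}\label{t:intersect}
Let $\Gamma_1,\Gamma_2$ be independent lattices defined over a number field, and let $E_i$ be $\Gamma_i$-stable. Then for every $g\in G$,
\[
\bdim(g\cdot E_1\cap E_2)\le\max\{0,\ \bdim E_1+\bdim E_2-1\}.
\]
\end{thm}

Section~\ref{s:comparison} applies these theorems to integer bases and to the regular, Rosen and Veech algorithms. For instance, take any ergodic Gauss-invariant measure of positive dimension carried by numbers with partial quotients $1$ and $2$. For almost every $x$, both $x+\sqrt2$ and $\pi x$ are normal for the regular continued fraction, and $x$ itself is $H_5$-normal.

\begin{rem}
Some hypothesis on the groups is needed, since commensurable lattices have the same bounded rays. For the same reason, the condition on $g$ in Theorem~\ref{t:normal}(2) is necessary. We do not know whether algebraicity of the entries can be dropped. We also do not prove Theorem~\ref{t:intersect} in the setting of Theorem~\ref{t:normal}(2), or with an integer base in place of one of the algorithms.
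\end{rem}

\subsection{Walks and geodesic flows}
Let $\alpha_1,\alpha_2,\dots$ be the inverse branches of the first algorithm along the orbit of $x$. The points $y_n=\Gamma g\alpha_1\cdots\alpha_n$ follow the geodesic toward $g\cdot x$ in the surface of the second algorithm. A failure of either theorem produces, in the limit, a stationary process $(y_n,\alpha_n)$. We show that the law of $y_0$ then has dimension three, and a count of words gives a contradiction.

The gain in dimension comes from a discretized projection theorem, applied to boxes with three different side lengths. This mechanism is due to B\'enard and He \cite{BH}, who use it for independent steps. Starting the process with a closing lemma follows \cite{BFLM,LM,BH}, and our control of excursions is a form of the method of \cite{EM}.

Our steps are not independent, and in Theorem~\ref{t:intersect} they depend strongly on the position. We replace independence by a comparison of two entropies: that of a word given its starting point, and that of a word given its end point. The gain takes place whenever the first is at least the second. In Theorem~\ref{t:normal} this is automatic. In Theorem~\ref{t:intersect} it holds for one of the two directions of time, and either direction will do.

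\subsection{Outline}
Section~\ref{s:walks} defines the processes that we use. Section~\ref{s:gain} shows that their dimension is zero or three, and Section~\ref{s:closing} excludes zero. Theorem~\ref{t:normal} is proved in Section~\ref{s:normal} and Theorem~\ref{t:intersect} in Section~\ref{s:intersect}. Section~\ref{s:comparison} compares the classical algorithms.

\section{Walks on the unit tangent bundle}\label{s:walks}

Normality for a subgroup of finite index implies normality for $\Gamma$. Stability and independence pass to subgroups of finite index. We therefore assume, until Section~\ref{s:comparison}, that $\Gamma$ is torsion free.

\subsection{Geometry}
For $A\in G$ put $|A|=2\log\|A\|=d(o,Ao)$, and let $A^+\in\PP$ be the end of the ray from $o$ through $Ao$. We give $\PP$ its angular metric. For $\xi\in\PP$ let $e_\xi$ be a unit vector on the line $\xi$, and let $k_\xi$ be the rotation taking $\infty$ to $\xi$. Then $A$ is $k_{A^+}a_{|A|}$ times a rotation, so
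\begin{equation}\label{e:vector}
\|A^{-1}e_\xi\|\ge\|A\|\sin d(\xi,A^+).
\end{equation}

We use the Hilbert--Schmidt norm on $\mathfrak g=\mathfrak{sl}_2(\R)$, and the associated left-invariant metric on $G$ and on $X$. Define linear forms on $\mathfrak g$ by
\[
k_\xi^{-1}vk_\xi=\begin{pmatrix}\ell^0_\xi(v)&\ell^-_\xi(v)\\ \ell^+_\xi(v)&-\ell^0_\xi(v)\end{pmatrix}.
\]
We have $ye^vA=yA\,e^{\Ad(A^{-1})v}$. With $\xi=A^+$,
\begin{equation}\label{e:adjoint}
\|\Ad(A^{-1})v\|\asymp e^{|A|}|\ell^+_\xi(v)|+|\ell^0_\xi(v)|+e^{-|A|}|\ell^-_\xi(v)|.
\end{equation}
Let $N_\xi$ be the unit vector with $\langle N_\xi,v\rangle=\ell^-_\xi(v)$. It spans the common kernel of $\ell^+_\xi$ and $\ell^0_\xi$.

Each of $\ell^\pm_\xi(v)$ is a quadratic form in $e_\xi$ of norm comparable to $\|v\|$. This has two consequences.
\begin{itemize}
\item[(Q1)] For $v\ne0$, each of the sets $\{\xi:|\ell^\pm_\xi(v)|\le r^2\|v\|\}$ is covered by two intervals of length $O(r)$.
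\item[(Q2)] If $\xi_1,\xi_2,\xi_3$ are at mutual distance at least $\theta$, then the vectors $N_{\xi_i}$ form a basis of determinant $\gg\theta^3$ in absolute value. So do the forms $\ell^+_{\xi_i}$.
\end{itemize}

Heights are submultiplicative up to a constant, and $\|A\|\ll\hgt(A)$. The number of matrices of height at most $Q$ is bounded by a power of $Q$.

\begin{lem}\label{l:height}
If the lattice $\Gamma$ is defined over a number field, then $\log\hgt(\gamma)\ll1+|\gamma|$ on $\Gamma$.
\end{lem}

\begin{proof}
Cut the segment $[o,\gamma o]$ into its cusp excursions and its pieces in the thick part. This writes $\gamma$ as a product of $O(1+|\gamma|)$ factors. Each factor belongs to a fixed finite set or is a power $P^j$ of one of finitely many parabolic elements, and the sum of the $\log|j|$ is $O(1+|\gamma|)$. The height of $P^j$ is at most polynomial in $j$.
\end{proof}

\subsection{Information}
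For a discrete random variable $U$ and any random variable $Z$, let $p(U|Z)$ be the conditional probability, given $Z$, of the value that $U$ takes. Put $\iota(U|Z)=-\log p(U|Z)$. This random variable satisfies the chain rule, and its mean is the entropy $H(U|Z)$.

By Markov's inequality, each of the following fails with probability at most $e^{-c}$:
\begin{itemize}
\item $\iota(U|Z,Z')\le\iota(U|Z)+c$;
\item $\iota(U|Z)\le\log N+c$, provided that $Z$ confines $U$ to a set of $N$ values.
\end{itemize}
An inequality between random variables with an error $o(n)$ is understood in probability, unless we say otherwise.

For $s>0$ we partition $\PP$ into equal intervals of length comparable to $e^{-s}$. We partition $X$ into the Voronoi cells of a maximal $e^{-s}$-separated set. The atoms containing $\xi$ and $y$ are written $[\xi]_s$ and $[y]_s$. A ball in $X$ of radius $r\le1$ meets $O((1+re^s)^3)$ cells.

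For a probability measure $\eta$ on $X$, let $\dim\eta$ be the supremum of the $\sigma$ such that
\[
\eta\{y:\eta([y]_s)>e^{-\sigma s}\}\longrightarrow0\qquad(s\to\infty).
\]
Thus $0\le\dim\eta\le3$.

\subsection{Regular walks}
A {\em walk} is a stationary process $(y_n,\alpha_n)_{n\in\Z}$, with $y_n\in X$ and with $\alpha_n$ in a countable subset of $G$, such that $y_n=y_{n-1}\alpha_n$. We write
\[
W_n=(\alpha_1,\dots,\alpha_n),\qquad A_n=\alpha_1\cdots\alpha_n,
\]
and we let $\eta$ be the law of $y_0$. Ergodicity is not assumed.

\begin{defin}
A walk is {\em regular} if there are constants $\chi>0$, $h\ge0$ and $0<\kappa\le1$ for which, with $t=\chi n$, the following hold.
\begin{itemize}
\item[(R1)] $|A_n|=t+o(n)$.
\item[(R2)] $\iota(W_n|y_0)\ge hn-o(n)$.
\item[(R3)] Both $\iota(W_n|[y_0]_{3t})$ and $\iota(W_n|[y_n]_{3t})$ are at most $hn+o(n)$.
\item[(R4)] $\iota([A_n^+]_{ut}\,|\,y_0)\ge\kappa ut-o(n)$ for each $u\in(0,1]$.
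\end{itemize}
\end{defin}

\section{Gaining dimension}\label{s:gain}

\subsection{Projections and boxes}
We use He's extension \cite[Theorem~1]{He} of Bourgain's projection theorem \cite{Bo}, in the case of planes in $\R^3$. Here $\mathcal N$ denotes covering number by balls of radius $\rho$.

\begin{thm}[He]\label{t:He}
Given $0<\sigma<3$ and $\kappa>0$, there is an $\eps>0$ such that the following holds for small $\rho$. Let $S$ be a subset of the unit ball of $\R^3$, and let $\lambda$ be a probability measure on unit vectors. Suppose that $\mathcal N(S)\ge\rho^{-\sigma+\eps}$. Suppose also that for every $r\ge\rho$, every ball $B$ of radius $r$ and every unit vector $v$,
\[
\mathcal N(S\cap B)\le\rho^{-\eps}r^\kappa\mathcal N(S),\qquad
\lambda\{N:|\langle N,v\rangle|\le r\}\le\rho^{-\eps}r^\kappa .
\]
Then, for $N$ outside a set of measure at most $\rho^\eps$, every $S'\subset S$ with $\mathcal N(S')\ge\rho^\eps\mathcal N(S)$ projects to a subset of $N^\perp$ of covering number at least $\rho^{-2\sigma/3-\eps}$.
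\end{thm}

The next lemma is a version of the supercritical multislicing estimate of \cite{BH}. We prove it in the form that we need. The total mass of a measure $\nu$ is written $|\nu|$.

\begin{lem}\label{l:boxes}
Given $0<\sigma<3$ and $\kappa>0$, there is a $c>0$ such that the following holds for small $\rho$. Let $\nu$ be a measure on the unit ball of $\mathfrak g$, and let $\lambda$ be a measure on $\PP$ with $|\lambda|\le1$. Suppose that, for all balls $B_r$ of radius $r$,
\[
\nu(B_r)\le\rho^{-c}r^\sigma\quad(\rho^2\le r\le1),\qquad
\lambda(B_r)\le\rho^{-c}r^\kappa\quad(\rho\le r\le1).
\]
Call a pair $(v,\xi)$ {\em heavy} if
\[
\nu\{v':|\ell^0_\xi(v'-v)|\le\rho,\ |\ell^+_\xi(v'-v)|\le\rho^2\}\ge\rho^{\sigma+c}.
\]
Then the heavy pairs have $(\nu\times\lambda)$-measure at most $\rho^c|\nu|$.
\end{lem}

\begin{proof}
Suppose not. Then $|\lambda|\ge\rho^c$. Put $\rho=e^{-t}$, and let $E_\xi$ be the set of $v$ for which $(v,\xi)$ is heavy. A {\em $\xi$-tube} is a cell of the $\rho\times\rho$ grid for the map $(\ell^0_\xi,\ell^+_\xi)$. A {\em $\xi$-box} is a cell of the $\rho\times\rho^2$ grid refining it. Implied constants depend only on $\sigma$ and $\kappa$.

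\medskip\noindent{\bf Step 1: tubes.}
Let $5\eps_0<1$ be the exponent given by Theorem~\ref{t:He} for $\sigma$ and $\min(\sigma,\kappa/2)$, and take $c$ much smaller than $\eps_0$. We claim that, for $\xi$ outside a set of $\lambda$-measure $\rho^{\eps_0}$,
\begin{equation}\label{e:tubes}
\text{a set of $\nu$-measure $\ge\rho^{\eps_0}$ meets more than $\rho^{-2\sigma/3-\eps_0}$ $\xi$-tubes.}
\end{equation}
Discard the cubes of side $\rho$ that have mass less than $\rho^5$. Sort the others into $O(t)$ classes, in each of which the mass varies by at most a factor two.

A class of total mass at least $\rho^{2\eps_0}$ satisfies the hypotheses on $S$ in Theorem~\ref{t:He}. By (Q1), the image of $\lambda/|\lambda|$ under $\xi\mapsto N_\xi$ satisfies the remaining hypothesis. A set of measure at least $\rho^{\eps_0}$ has mass at least $\rho^{2\eps_0}$ in one class, and so it meets a proportion $\gg\rho^{3\eps_0}$ of the cubes of that class. This proves the claim.

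\medskip\noindent{\bf Step 2: three directions.}
Remove the exceptional directions from $\lambda$. We still have $\int\nu(E_\xi)\,d\lambda\ge\rho^c|\nu|/2$. By H\"older's inequality,
\[
\int\nu(E_{\xi_1}\cap E_{\xi_2}\cap E_{\xi_3})\,d\lambda^3\ge\rho^{3c}|\nu|/8.
\]
The triples in which two directions are within $\rho^{5c/\kappa}$ of each other have measure at most $3\rho^{4c}$. So there are three directions $\xi_i$, at mutual distance at least $\rho^{5c/\kappa}$ and satisfying \eqref{e:tubes}, for which $E'=\bigcap E_{\xi_i}$ has $\nu(E')\ge\rho^{4c}|\nu|$.

\medskip\noindent{\bf Step 3: entropy.}
Write $|\nu|=\rho^\beta$, so that $\beta\ge-c$. Choose a random point according to $\nu$ conditioned on $E'$. Let $C_1$ and $C_2$ be its cubes of sides $\rho$ and $\rho^2$. Let $T_i$ and $B_i$ be its $\xi_i$-tube and $\xi_i$-box. The inequalities in the next two displays hold up to $O(ct)$.

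The set $E_{\xi_i}$ meets $O(|\nu|\rho^{-\sigma-c})$ boxes, by the definition of a heavy pair. With the hypothesis on $\nu$, this gives
\[
H(B_i)\le(\sigma-\beta)t,\qquad H(C_1)\ge(\sigma-\beta)t,\qquad H(C_2)\ge(2\sigma-\beta)t .
\]
The box determines the tube, and $C_1$ determines the tube up to boundedly many choices. Hence $H(B_i)\ge H(T_i)+H(B_i|C_1)-O(1)$.

By (Q2), the three boxes together determine $C_2$ up to $\rho^{-O(c)}$ choices. So $\sum H(B_i|C_1)\ge H(C_2)-H(C_1)-O(ct)$. In the basis $(N_{\xi_i})$, the tube $T_i$ records the two coordinates other than the $i$th, again up to $\rho^{-O(c)}$ choices. Han's inequality therefore gives $\sum H(T_i)\ge2H(C_1)-O(ct)$. Altogether,
\[
3(\sigma-\beta)t\ \ge\ \sum_iH(T_i)+H(C_2)-H(C_1)\ \ge\ H(C_1)+H(C_2).
\]
It follows in turn that
\[
\beta=O(c),\qquad H(C_1)\le\sigma t+O(ct),\qquad \sum_iH(T_i)\le2\sigma t+O(ct).
\]

Now $\nu(E')\ge\rho^{O(c)}$. By \eqref{e:tubes}, any $\rho^{-2\sigma/3-\eps_0}$ of the $\xi_i$-tubes together have probability at most $\rho^{\eps_0-O(c)}$. Thus $H(T_i)\ge(2\sigma/3+\eps_0/2)t$ for each $i$. This is a contradiction when $c$ is small compared with $\eps_0$.
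\end{proof}

\subsection{Zero or three}

\begin{prop}\label{p:gain}
For a regular walk, $\dim\eta$ is $0$ or $3$.
\end{prop}

\begin{proof}
Suppose that $\sigma=\dim\eta$ lies strictly between $0$ and $3$. Let $c$ be given by Lemma~\ref{l:boxes}, and let $\eps$ be much smaller than $c$, with $1/\eps$ an integer. Fix $\delta>0$ and a compact set $K$ with $\eta(K)>1-\delta$. Let $n$ be large, and put $t=\chi n$ and $\rho=e^{-t}$.

Call $y\in K$ {\em typical} if $\eta([y]_s)\le e^{-\sigma s+\eps t}$ for each $s\in\eps t\,\Z\cap[3t,5t]$. Let $\eta_0$ be the restriction of $\eta$ to the typical points. Its mass is at least $1-\delta-o(1)$.

Let $Y$ be a cell of level $3t$ meeting $K$, with centre $y_Y$. Write its points as $y_Y\exp(2e^{-3t}v)$ with $\|v\|\le1$. Let $\nu_Y$ be the measure $e^{3\sigma t}\eta_0|_Y$ in the coordinate $v$.

Consider the law of $A_n^+$ given that $y_0\in Y$. Call $\xi$ {\em typical for $Y$} if this law gives $[\xi]_s$ mass at most $e^{-\kappa s+\eps t}$ for each $s\in\eps t\,\Z\cap(0,t]$. Let $\lambda_Y$ be the restriction of the law to these $\xi$. Then $\nu_Y$ and $\lambda_Y$ satisfy the hypotheses of Lemma~\ref{l:boxes}.

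Let $\mathcal G$ be the event that $y_0$ is typical, that $A_n^+$ is typical for $[y_0]_{3t}$, that $\bigl||A_n|-t\bigr|\le\eps t$, and that
\[
p(W_n|y_0)\le e^{-hn+\eps t},\qquad
p(W_n|[y_0]_{3t}),\ p(W_n|[y_n]_{4t})\ge e^{-hn-\eps t}.
\]
By (R1)--(R4), its probability is at least $1-\delta-o(1)$.

On $\mathcal G$ we have $p(W_n|y_0)\le e^{2\eps t}p(W_n|[y_0]_{3t})$. So, on $\mathcal G$ and over each cell $Y$, the law of $(y_0,A_n^+)$ is at most $e^{2\eps t}$ times $\eta_0\times\lambda_Y$. By Lemma~\ref{l:boxes}, the part of $\mathcal G$ on which this pair is heavy has probability at most $e^{(2\eps-c)t}$. Remove that part from $\mathcal G$.

Now fix a cell $Y'$ of level $4t$, and a word $w$ with product $A$ satisfying $\bigl||A|-t\bigr|\le\eps t$. By \eqref{e:adjoint}, two points of $Y'A^{-1}$ differ by some $e^v$ with
\[
\|v\|\ll e^{-3t+\eps t},\qquad|\ell^0_{A^+}(v)|\ll e^{-4t},\qquad|\ell^+_{A^+}(v)|\ll e^{-5t+\eps t}.
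\]
Hence $Y'A^{-1}$ meets $e^{O(\eps t)}$ cells $Y$ of level $3t$. Within such a cell the group law is additive up to $O(e^{-6t})$. So in the coordinate of $Y$, the set $Y'A^{-1}$ is covered by $e^{O(\eps t)}$ of the $A^+$-boxes.

A box that contains a point $v$ with $(v,A^+)$ not heavy has $\nu_Y$-measure less than $\rho^{\sigma+c}$. Therefore
\[
\bP(\mathcal G,\ W_n=w,\ y_n\in Y')\le e^{-hn+\eps t}\,e^{O(\eps t)}\,e^{-(4\sigma+c)t}.
\]
For a given $Y'$, at most $e^{hn+\eps t}$ words occur on $\mathcal G$. Summing over them, we obtain
\[
\bP(\mathcal G,\ y_n\in Y')\le e^{-(4\sigma+c/2)t}.
\]

The law of $y_n$ is $\eta$. So the cells of level $4t$ whose $\eta$-measure exceeds $e^{-(4\sigma+c/4)t}$ have total measure at most $\delta+o(1)$. Since $\delta$ is arbitrary, $\dim\eta\ge\sigma+c/16$. This contradicts the definition of $\sigma$.
\end{proof}

\subsection{Counting words}
We use full dimension only through the following lemma.

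\begin{lem}\label{l:count}
Let a walk satisfy (R2), and suppose that $\dim\eta=3$. Suppose that, with probability tending to one, $W_n$ lies in a set of $e^{h_1n+o(n)}$ words. To each word $w$ of length $n$ attach a set $Z_w\subset X$ whose $2e^{-t}$-neighbourhood has volume at most $e^{-\theta t}$, where $t=\chi n$. If $\theta\chi>h_1-h$, then $\bP(y_0\in Z_{W_n})\to0$.
\end{lem}

\begin{proof}
Restrict to the event that $y_0$ lies in a large compact set, that $\eta([y_0]_t)\le e^{-3t+\eps n}$, and that $p(W_n|y_0)\le e^{-hn+\eps n}$. This loses arbitrarily little probability for large $n$. Cells meeting the compact set have volume comparable to $e^{-3t}$. So each word contributes $O(e^{-hn+2\eps n-\theta t})$, and we sum over the words.
\end{proof}

\section{Positive dimension}\label{s:closing}

When $\Gamma\subset\PSL(2,\Z)$, let $\mathcal R(Q)\subset X$ be the image of the integer matrices with determinant between $1$ and $Q$. This is a finite set, and right multiplication by $\PSL(2,\Z)$ preserves it.

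The preimage of $\mathcal R(Q)$ in $G$ is $c/Q$-separated for an absolute constant $c$. Indeed, the quotient of two distinct points is represented by a non-scalar integer matrix of determinant at most $Q^2$.

\begin{prop}\label{p:closing}
Let a walk satisfy (R1) and (R4), with steps in a group $\Lambda$. Suppose that $\Gamma$ and $\Lambda$ are defined over a number field, and that $\log\hgt(A_n)\le C_0n+o(n)$ for some constant $C_0$. Suppose also that one of the following holds.
\begin{enumerate}
\item $\Lambda$ is independent of $\Gamma$.
\item $\Gamma$ and $\Lambda$ lie in $\PSL(2,\Z)$, and $\eta\{y:d(y,\mathcal R(e^t))<e^{-5t}\}\to0$ as $t\to\infty$ in $\chi\Z$.
\end{enumerate}
Then $\dim\eta>0$.
\end{prop}

\begin{proof}
Suppose that $\dim\eta=0$. Let $C$ be a large constant, to be chosen later, and let $\eps$ be much smaller than $\kappa^2/C$. There are $\delta>0$ and arbitrarily large $t=\chi n$ for which some $e^{\eps Ct}$ cells of level $Ct$ have total measure at least $3\delta$.

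Call a word {\em typical} for $y_0$ if
\[
\bigl||A_n|-t\bigr|\le\eps t,\qquad \hgt(A_n)\le e^{(C_0+1)n},
\]
and $p([A_n^+]_{ut}|y_0)\le e^{-\kappa ut+\eps t}$ for $u=1$ and for $u=\kappa/3$. The point $y_n$ has law $\eta$. So there is a set of $y_0$, of measure at least $\delta$ and inside a fixed compact set, with the following property. Given $y_0$, the typical words that lead to one particular cell of level $Ct$ have probability at least $\delta e^{-\eps Ct}$.

Fix such a $y_0$, with a lift $\tilde y$ in a fixed compact subset of $G$. Fix the product $A$ of one of these words. The product $A'$ of any of them satisfies
\begin{equation}\label{e:collide}
\tilde yA'=\gamma\,\tilde yA\,e^v,\qquad\gamma\in\Gamma,\quad\|v\|\ll e^{-Ct}.
\end{equation}

\medskip\noindent{\bf Step 1: the elements $\gamma$ do not all commute.}
If they did, they would lie in a cyclic group. Then every $A'$ would have the form $P^jAe^v$ for a single non-trivial $P\in\tilde y^{-1}\Gamma\tilde y$. The point $A'^+$ is within $O(e^{-t+\eps t})$ of $(P^jA)^+$.

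Suppose first that all the exponents $j$ satisfy $|j|\le e^{\kappa t/2}$. This is so if $P$ is hyperbolic, since then $|j|=O(t)$. Typicality with $u=1$ bounds the total probability of our words by $O(e^{-\kappa t/2+2\eps t})$.

Otherwise $P=1+N$ is unipotent, with $\|N\|\gg1$, and some exponent $j$ has $|j|>e^{\kappa t/2}$. From $P^jA=A+jNA$ we get $\|NA\|\ll e^{(t+\eps t-\kappa t)/2}$. For any $B=P^iA$ we have $NB=NA$, and
\[
\|NB\|\ge\|N\|\,\|B\|\sin d(B^+,\ker N).
\]
So all the points $A'^+$ lie within $O(e^{-\kappa t/2+\eps t})$ of $\ker N$. Typicality with $u=\kappa/3$ bounds the total probability by $O(e^{-\kappa^2t/3+\eps t})$.

Both bounds are smaller than $\delta e^{-\eps Ct}$, which is a contradiction.

\medskip\noindent{\bf Step 2: closing.}
Take non-commuting elements $\gamma_1,\gamma_2$ in \eqref{e:collide}, and let $\lambda_1,\lambda_2\in\Lambda$ be the corresponding elements $A'A^{-1}$. Choose the signs of the matrices suitably. Then the linear map
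\[
\mathcal M(Z)=(\gamma_1Z-Z\lambda_1,\ \gamma_2Z-Z\lambda_2)
\]
on $2\times2$ matrices satisfies $\|\mathcal M(\tilde y)\|\ll e^{(2-C)t}$.

By Lemma~\ref{l:height}, the entries of $\mathcal M$ have height $e^{O(t)}$. Here and below the constants in the exponents do not depend on $C$. By Liouville's inequality, the non-zero minors of $\mathcal M$, and hence its non-zero singular values, are at least $e^{-O(t)}$. So $\tilde y$ is within $e^{O(t)-Ct}$ of a matrix $Z\in\ker\mathcal M$. If $C$ is large, then $\det Z>0$.

Thus $\Gamma\cap Z\Lambda Z^{-1}$ contains $\gamma_1$ and $\gamma_2$, and it is not elementary. In case (1) this is a contradiction.

In case (2), only scalars commute with both $\gamma_1$ and $\gamma_2$, so $\ker\mathcal M$ is a line. By Cramer's rule it is spanned by an integer matrix with entries $e^{O(t)}$. Hence there is an integer $C_1$, independent of $C$, such that $y_0$ is within $e^{(C_1-C)t}$ of $\mathcal R(e^{C_1t})$. Take $C\ge7C_1$. The conclusion holds on a set of measure at least $\delta$ for arbitrarily large $t$, which contradicts hypothesis (2).
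\end{proof}

\section{Normal numbers}\label{s:normal}

\subsection{Excursions}
We consider two depth functions on $X$.

For the first, take one $\Gamma$-orbit of vectors in $\R^2$ for each cusp. Scale these so that $|\det(e,e')|\ge1$ whenever $e'\ne\pm e$. Let $D(\Gamma\tilde y)$ be the maximum of $0$ and the numbers $-2\log\|\tilde y^{-1}e\|$. The sublevel sets of $D$ are compact. If $\Gamma$ is cocompact, then $D=0$.

The second is used only when $\Gamma\subset\PSL(2,\Z)$, and only with steps in $\PSL(2,\Z)$. It depends on a parameter $t$, and is
\[
D(y)=\max\{0,-\log d(y,\mathcal R(e^t))\}.
\]

\begin{lem}\label{l:depth}
Let $D$ be either depth function, and let $t$ be large. One can attach measurably to each $y$ with $D(y)<\infty$ a set $J(y)\subset\PP$, covered by two intervals of length $O(e^{-t/10})$, with the following property.

Let $z_{j+1}=z_jB_j$ with $D(z_0)<\infty$. Call $j$ {\em bad} if $\bigl||B_j|-t\bigr|>t/10$ or $B_j^+\in J(z_j)$. Then
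\[
\frac t2\,\#\{0\le j<N:D(z_j)>5t\}\le D(z_0)+\sum_{j<N,\ j\text{ bad}}(|B_j|+t).
\]
\end{lem}

\begin{proof}
We always have $D(yB)\le D(y)+|B|+O(1)$. We show that at a step which is not bad,
\begin{equation}\label{e:drift}
D(yB)\le\max\{D(y)-t/2,\ 4t\}.
\end{equation}
Summing the increments of $\max\{D,4t\}$ then gives the lemma. We may assume that $D(yB)>4t$.

For the first function, the vector $e$ that realizes $D(yB)$ has $\|\tilde y^{-1}e\|<1$. Up to sign there is only one such vector, so $y$ determines it. Let $J(y)$ be the $e^{-t/10}$-neighbourhood of the line of $\tilde y^{-1}e$. Then \eqref{e:vector} gives \eqref{e:drift}.

For the second function, take the point of $\mathcal R(e^t)$ that realizes $D(yB)$ and multiply it by $B^{-1}$. We obtain $\tilde y=re^v$, with $r$ in the preimage of $\mathcal R(e^t)$ and $0<\|v\|\ll e^{-2t}$. That preimage is $ce^{-t}$-separated, so $y$ determines $v$. Let
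\[
J(y)=\{\xi:|\ell^+_\xi(v)|\le e^{-t/5}\|v\|\}.
\]
Then (Q1) and \eqref{e:adjoint} finish the proof.
\end{proof}

\subsection{Large deviations}
Let $\phi$ be a compactly supported Lipschitz function on $X$, with mean $\bar\phi$. Put
\[
\Psi_t(z)=\Bigl|\frac1t\int_0^t\phi(za_s)\,ds-\bar\phi\Bigr|.
\]
The following estimate is standard. We include a proof because of the cusps.

\begin{lem}\label{l:ldp}
For $K$ compact and $\eps>0$, there is a $\theta>0$ such that the set $\{z\in K:\Psi_t(z)>\eps\}$ has volume at most $e^{-\theta t}$ for large $t$.
\end{lem}

\begin{proof}
Let $\bar u(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. By Fubini's theorem it is enough to bound the measure of the $x\in[0,1]$ with $\Psi_t(z\bar u(x))>\eps$, uniformly for $z$ in a compact set.

Expand $x$ in a large integer base $M=e^L$, with digits $d_1,d_2,\dots$. Put $z_0=z$ and $z_j=z_{j-1}\bar u(d_j/M)a_L$. Then
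\[
z\bar u(x)a_{jL}=z_j\bar u(\{M^jx\}).
\]
Apply Lemma~\ref{l:depth} to the first depth function, with $L$ in place of $t$. Given the earlier digits, a step is bad with probability $O(e^{-L/10})$. Let $\eps'$ be small, and take $L$ large. By Azuma's inequality, outside an exponentially small set of $x$, all but a proportion $\eps'$ of the $z_j$ lie in $K'=\{D\le5L\}$.

Let $F_j$ be the average of $\phi(z\bar u(x)a_s)$ over $jL\le s\le(j+1)L$. Expanding horocycle arcs based in $K'$ equidistribute uniformly. So for $m$ large, $\bE(F_{j+m}|d_1,\dots,d_j)$ is within $\eps'$ of $\bar\phi$ whenever $z_j\in K'$. Also, $F_j$ is within $\eps'$ of a function of $d_1,\dots,d_{j+m}$. Azuma's inequality, applied in each residue class modulo $2m$, finishes the proof.
\end{proof}

\subsection{The digit process}
We now place ourselves in the setting of Theorem~\ref{t:normal}. Put $\alpha_j(x)=M_i^{-1}$ when $f^{j-1}(x)\in I_i$, so that $x=A_n\cdot f^n(x)$.

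Extend the digits to a two-sided ergodic process $\omega=(\alpha_j)_{j\in\Z}$, with law $\bP_0$ and shift $S$. The {\em past} is $(\alpha_j)_{j\le0}$. The condition on heights makes both $|\alpha_1|$ and $\iota(\alpha_1)$ integrable. Let $h$ be the entropy of the process, and let $\chi=\int\log|f'|\,d\mu$.

By Birkhoff's theorem, $\|A_n^{-1}e_x\|=e^{-\chi n/2+o(n)}$ almost surely. By Oseledets' theorem, the exponents of $A_n^{-1}$ are therefore $\pm\chi/2$. With \eqref{e:vector}, this gives almost surely
\begin{equation}\label{e:track}
|A_n|=\chi n+o(n),\qquad d(A_n^+,x)\le e^{-\chi n+o(n)}.
\end{equation}
The first relation also holds in $L^1$. In particular $x$ is a function $\xi(\omega)$ of the future digits. The Shannon--McMillan and Birkhoff theorems give
\begin{equation}\label{e:smb}
\iota(W_n)=hn+o(n),\qquad\iota(W_n|\text{past})=hn+o(n).
\end{equation}

\begin{lem}\label{l:past}
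There is a $\kappa>0$ such that $\iota([\xi]_{\chi n}|\text{past})\ge\kappa\chi n-o(n)$.
\end{lem}

\begin{proof}
Let $J=[\xi]_{\chi n}$. By \eqref{e:track}, $\iota(J|W_n)=o(n)$. Hence $\iota(W_n|J)=hn-\iota(J)+o(n)$. It follows that
\[
hn-o(n)\le\iota(W_n|\text{past})\le\iota(J|\text{past})+hn-\iota(J)+o(n).
\]
Since $\mu$ has positive dimension, $\iota(J)\ge\kappa\chi n-o(n)$.
\end{proof}

\subsection{Limit walks}
Put $y_j=\Gamma gA_j$. For each $\omega$, consider the empirical measures of the sequence $(S^j\omega,\xi(S^j\omega),y_j)$ over $0\le j<N$.

\begin{prop}\label{p:limits}
For almost every $\omega$ these measures are tight, and every limit defines a regular walk with $\dim\eta=3$. The constants $\chi$ and $h$ of this walk are those above.
\end{prop}

\begin{proof}
By Birkhoff's theorem, the marginals on the first two coordinates converge to the law of $(\omega,\xi(\omega))$.

\medskip\noindent{\bf Step 1: excursions.}
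Fix $n$ large and put $t=\chi n$. Let $D$ be the first depth function or, in case (2) of the theorem, either of the two. In case (2) the hypothesis on $g$ gives $D(y_0)<\infty$. Apply Lemma~\ref{l:depth} to the blocks $B_j=\alpha_{j+1}\cdots\alpha_{j+n}$, in each residue class of $j$ modulo $n$.

Consider first the $j$ with $\bigl||B_j|-t\bigr|>t/10$. By Birkhoff's theorem and the $L^1$ convergence in \eqref{e:track}, their contribution to $\frac1N\sum_{j\text{ bad}}(|B_j|+t)$ tends to a limit which is $o(t)$ as $n\to\infty$.

Next, $y_j$ depends only on the digits up to time $j$. So the probability that $B_j^+\in J(y_j)$, given those digits, is at most $\delta_n(S^j\omega)$, where
\[
\delta_n=2\sup_{J'}\bP_0(A_n^+\in J'\,|\,\text{past})
\]
and $J'$ runs over the intervals of the length given in Lemma~\ref{l:depth}. By Lemma~\ref{l:past}, the law of $\xi$ given the past has no atoms. With \eqref{e:track}, this shows that $\bE\,\delta_n\to0$. By the law of large numbers for bounded martingale differences, these $j$ have upper density at most $\bE\,\delta_n$ almost surely.

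So almost surely the $j$ with $D(y_j)>5t$ have upper density at most $\eps_n$, for constants $\eps_n\to0$. The first depth function gives tightness. In case (2), the second gives hypothesis (2) of Proposition~\ref{p:closing} for every limit, because the set $\{D>5t\}$ is open.

\medskip\noindent{\bf Step 2: conditional independence.}
Every limit $\bP$ is invariant under $(\omega,y)\mapsto(S\omega,y\alpha_1)$, and so it defines a walk. We claim that, under $\bP$, the point $y_0$ is independent of the future digits given the past.

Let $\psi$ be a bounded function of finitely many future digits, and let $\bar\psi=\bE(\psi|\text{past})$. Let $\varphi$ be a bounded continuous function of $y$ and of finitely many past digits. The law of large numbers for martingale differences, applied in residue classes, gives almost surely
\[
\frac1N\sum_{j<N}\varphi(S^j\omega,y_j)\,(\psi-\bar\psi)(S^j\omega)\longrightarrow0.
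\]
Approximate $\bar\psi$ in $L^1(\bP_0)$ by functions of finitely many digits, and use Birkhoff's theorem to control the error. We obtain $\int\varphi\,(\psi-\bar\psi)\,d\bP=0$ for every limit $\bP$. A countable family of pairs $(\varphi,\psi)$ suffices to prove the claim.

\medskip\noindent{\bf Step 3: regularity.}
Condition (R1) is \eqref{e:track}. By Step 2 and \eqref{e:smb},
\[
\iota(W_n|y_0)\ge\iota(W_n|y_0,\text{past})-o(n)=hn-o(n),
\]
which is (R2). Condition (R3) follows from $\iota(W_n)=hn+o(n)$. For (R4), combine Step 2 with Lemma~\ref{l:past} at time $\lfloor un\rfloor$, and use \eqref{e:track} to pass from $\xi$ to $A_n^+$.

The bound on $\hgt(A_n)$ in Proposition~\ref{p:closing} follows from Birkhoff's theorem. Propositions~\ref{p:closing} and~\ref{p:gain} now give $\dim\eta=3$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:normal}}
Fix $\phi$ as in Lemma~\ref{l:ldp}, and let $\bP$ be a limit as in Proposition~\ref{p:limits}. We first show that
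\begin{equation}\label{e:psi}
\bE\,\Psi_t(y_0k_\xi)\longrightarrow0\qquad(t=\chi n\to\infty).
\end{equation}

For a word $w$ with product $A$, and a compact set $K$, let
\[
Z_w=\{y\in K:\Psi_t(yk_{A^+})>\eps\}.
\]
Moving $z$ by $O(e^{-t})$ changes $\Psi_t(z)$ by $O(1/t)$. So by Lemma~\ref{l:ldp}, the $2e^{-t}$-neighbourhood of $Z_w$ has exponentially small volume, uniformly in $w$. By \eqref{e:smb}, Lemma~\ref{l:count} applies with $h_1=h$. It shows that $\Psi_t(y_0k_{A_n^+})\to0$ in probability. By \eqref{e:track}, replacing $A_n^+$ by $\xi$ changes this quantity by $o(1)$. This proves \eqref{e:psi}.

It remains to pass from the walk to the geodesic. Let $u(r)=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$ and $\xi_j=\xi(S^j\omega)$. Since $\alpha_1\cdot\xi_1=\xi_0$, we can write
\[
\alpha_1k_{\xi_1}=k_{\xi_0}\,a_{b(\omega)}\,u(r(\omega)).
\]
Here $b$ and $\log^+|r|$ are integrable, and $b$ has mean $\chi$. Let $b_j$ be the Birkhoff sums of $b$. Iterating, we obtain
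\begin{equation}\label{e:iwasawa}
A_jk_{\xi_j}=k_{\xi_0}\,a_{b_j}\,u(r_j),\qquad r_j=\sum_{i<j}e^{b_{i+1}-b_j}\,r(S^i\omega).
\end{equation}
The same sum over all integers $i<j$ converges absolutely almost surely. So $|r_j|\le V(S^j\omega)$ for an almost surely finite function $V$.

Let $z=\Gamma gk_{\xi_0}$. Its geodesic ray ends at $g\cdot x$. By \eqref{e:iwasawa},
\[
y_jk_{\xi_j}a_s=z\,a_{b_j+s}\,u(e^{-s}r_j).
\]
Hence the two integrals
\[
\int_0^t\phi(y_jk_{\xi_j}a_s)\,ds\qquad\text{and}\qquad\int_{b_j}^{b_{j+n}}\phi(za_s)\,ds
\]
differ by at most a constant times
\[
\min\{t,\ 1+\log^+V(S^j\omega)\}+|b_{j+n}-b_j-t|.
\]
This is a stationary quantity whose mean is $o(t)$.

Now let $N\to\infty$ along a sequence for which the empirical measures converge to $\bP$. The sum over $j<N$ of the second integral telescopes to $n\int_0^{\chi N}\phi(za_s)\,ds+o(N)$. Dividing by $tN$, we find
\[
\limsup_N\Psi_{\chi N}(z)\le\bE\,\Psi_t(y_0k_\xi)+o(1),
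\]
where $o(1)$ refers to $n\to\infty$. By \eqref{e:psi}, the left side is zero.

By tightness, every sequence of integers $N$ has a subsequence of this kind. So $\Psi_T(z)\to0$ as $T\to\infty$, almost surely. Letting $\phi$ run over a countable dense family proves the theorem.\qed

\section{Intersections}\label{s:intersect}

We now prove Theorem~\ref{t:intersect}. Let $\Gamma=\Gamma_2$, and put
\[
E=E_1\cap g^{-1}\cdot E_2,\qquad d=\bdim E,\qquad d_i=\bdim E_i.
\]
We assume that $d>0$, and show that $d\le d_1+d_2-1$.

\subsection{Coding}
The rays toward $E_1$ stay within some distance $R$ of $\Gamma_1o$. Fix a large number $\tau$. For $x\in E$ and $j\ge0$, choose $A_j\in\Gamma_1$ such that $A_jo$ is within $R$ of the point at distance $j\tau$ on $[o,x)$. Take $A_0=1$, and put
\[
\alpha_j=A_{j-1}^{-1}A_j,\qquad y_j=\Gamma gA_j.
\]
The $\alpha_j$ lie in a finite set.

By stability, there are a finite set $\Phi\subset G$ and a compact set $\mathcal K\subset G$ with the following properties. The point $A_j^{-1}\cdot x$ lies in $\Phi\cdot E_1$. The point $y_j$ has a lift in $\mathcal K$ that maps $A_j^{-1}\cdot x$ into $\Phi\cdot E_2$.

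A word $W_N$ confines $x$ to an interval of length $O(e^{-\tau N})$. So along some sequence of integers $N$, at least $e^{(d-o(1))\tau N}$ words occur. Choose one $x$ for each word, and pick one of these points uniformly at random. Shift the sequence $(y_j,\alpha_j)$ by an independent uniform time in $[0,N)$. Let $\bP$ be a weak limit of the resulting laws.

This limit is a walk. For $j\le0$ define $A_j$ by $A_{j-1}=A_j\alpha_j^{-1}$. The following closed conditions hold almost surely.
\begin{itemize}
\item[(a)] There is a unit speed geodesic $c$ with $d(A_jo,c(j\tau))\le R$ for all $j\in\Z$.
\item[(b)] Its forward end $\xi$ lies in $\Phi\cdot\overline{E_1}$.
\item[(c)] The point $y_0$ has a lift $\tilde y\in\mathcal K$ with $\tilde y\cdot\xi\in\Phi\cdot\overline{E_2}$.
\end{itemize}

By (a), condition (R1) holds with $\chi=\tau$. Also by (a), for $m\le n$ the interval $[A_n^+]_{\tau m}$ confines each of the points $A_1o,\dots,A_mo$ to a ball whose radius depends only on $R$. Since $\Gamma_1$ is discrete,
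\begin{equation}\label{e:words}
[A_n^+]_{\tau m}\ \text{ confines $W_m$ to a set of at most $C^m$ words,}
\end{equation}
where $C$ does not depend on $\tau$. We take $\tau$ so large that $d\tau>\log C$.

\subsection{The two entropies}
Put
\[
h=H(\alpha_1\,|\,y_0,\alpha_0,\alpha_{-1},\dots).
\]
This is the infimum of
\begin{equation}\label{e:finite}
H(\alpha_1\,|\,\mathcal Q(y_0),\alpha_0,\dots,\alpha_{1-l})
\end{equation}
over integers $l$ and finite partitions $\mathcal Q$ of $X$ with $\eta$-null boundaries.

Before the passage to the limit, $y_j$ is a function of $W_j$. So by concavity, the quantity \eqref{e:finite} for the $N$th law is at least
\[
\frac1N\sum_{j<N}H(\alpha_{j+1}|W_j)-o(1)=\frac1NH(W_N)-o(1).
\]
It follows that $h\ge d\tau$.

Invariant events are measurable with respect to the past of the walk. So $h$ is the average of its values on the ergodic components. We replace $\bP$ by a component on which $h\ge d\tau$.

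\begin{lem}\label{l:twoentropies}
With $t=\tau n$, both $\iota(W_n|y_0)$ and $\iota(W_n|[y_0]_{3t})$ equal $hn+o(n)$.
\end{lem}

\begin{proof}
By the chain rule and Birkhoff's theorem, the information of $W_n$ given $y_0$ and all past digits is $hn+o(n)$. So both quantities are at least $hn-o(n)$. It now suffices to show that $H(W_n|[y_0]_{3t})\le hn+o(n)$.

Choose $\mathcal Q$ and $l$ for which \eqref{e:finite} is less than $h+\eps$. Let $y'$ be the centre of $[y_0]_{3t}$. For $j\le n$, the point $y'A_j$ is determined by $[y_0]_{3t}$ and $W_j$, and it lies within $O(e^{-2t})$ of $y_j$. So $\mathcal Q(y'A_j)=\mathcal Q(y_j)$ with probability $1-o(1)$, uniformly in $j$. By Fano's inequality,
\[
H(\alpha_{j+1}\,|\,[y_0]_{3t},W_j)\le h+\eps+o(1)\qquad(l\le j<n).
\]
We sum over $j$ and let $\eps\to0$.
\end{proof}

The reversed process $(y_{-j},\alpha_{1-j}^{-1})$ is also an ergodic walk. It has the same measure $\eta$, and it satisfies (a) and \eqref{e:words}. Let $h'$ be its entropy, defined in the same way as $h$. Lemma~\ref{l:twoentropies}, applied to the reversed walk, shows that $\iota(W_n|y_n)$ and $\iota(W_n|[y_n]_{3t})$ equal $h'n+o(n)$.

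\begin{prop}\label{p:full}
We have $\dim\eta=3$.
\end{prop}

\begin{proof}
Of the walk and its reverse, take the one with the larger entropy, and call that entropy $h^*$. Conditions (R2) and (R3) hold for this walk with the constant $h^*$. By \eqref{e:words} with $m=\lfloor un\rfloor$, this walk also satisfies
\[
\iota([A_n^+]_{\tau m}|y_0)\ge\iota(W_m|y_0)-m\log C-o(n)=(h^*-\log C)m-o(n).
\]
Since $h^*\ge d\tau>\log C$, this is (R4). So the walk is regular. Its steps lie in a finite subset of $\Gamma_1$, which is independent of $\Gamma$. Propositions~\ref{p:closing} and~\ref{p:gain} apply.
\end{proof}

\subsection{Proof of Theorem~\ref{t:intersect}}
We return to the forward walk, and put $t=\tau n$. The point $A_n^+$ is within $O(e^{-t})$ of $\xi$. By (b) and \eqref{e:words}, the word $W_n$ takes at most $e^{h_1n+o(n)}$ values, where
\[
h_1=d_1\tau+\log C.
\]

For a word $w$ with product $A$, let $Z_w$ be the image in $X$ of the set of $\tilde y\in\mathcal K$ for which $\tilde y\cdot A^+$ is within $C'e^{-t}$ of $\Phi\cdot E_2$. If the constant $C'$ is large enough, then (c) shows that $y_0\in Z_{W_n}$ almost surely.

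The map $\tilde y\mapsto\tilde y\cdot A^+$ is a submersion, uniformly in $A^+$. So the $2e^{-t}$-neighbourhood of $Z_w$ has volume at most $e^{-(1-d_2)t+o(t)}$. By Proposition~\ref{p:full} and Lemma~\ref{l:count}, we must have $(1-d_2)\tau\le h_1-h$. Therefore
\[
d\le\frac h\tau\le d_1+d_2-1+\frac{\log C}\tau .
\]
Letting $\tau\to\infty$ proves the theorem.\qed

\section{The comparison}\label{s:comparison}

We use the symmetrized Rosen map and the multiplicative Veech map as they are defined in \cite{AS}. The Rosen map of index $q$ has its branches in $H_q$. The Veech map of even index $q$ has its branches in a conjugate of a subgroup of index two of $H_q$. Both maps are uniformly expanding, and both groups are defined over a number field. For the regular continued fraction we use the square of the Gauss map, whose branches lie in $H_3$. Put $K_q=\Q(\cos2\pi/q)$.

\begin{lem}\label{l:independent}
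If $K_q\ne K_{q'}$, then $H_q$ and $H_{q'}$ are independent. A group of affine maps is independent of every lattice.
\end{lem}

\begin{proof}
We claim that if $\gamma\in H_q$ is hyperbolic, then the trace of $\gamma^2$ generates $K_q$. For $q=3,4,6$ this trace is an integer and $K_q=\Q$. For other $q$, a subgroup of index at most two of $H_q$ is conjugate to the Veech group of a surface built from regular $q$-gons \cite{V}. The trace field of that group is $K_q$. The trace of any hyperbolic element of a Veech group generates its trace field \cite{KS,Mc}. This proves the claim.

Hence conjugates of $H_q$ and $H_{q'}$ have no hyperbolic element in common, and their intersection is elementary. The last assertion holds because a group of affine maps fixes $\infty$.
\end{proof}

\begin{cor}\label{c:normal}
Let $\mu$ be an ergodic invariant probability measure of positive dimension for one of the maps below. For the continued fraction maps, assume that the logarithm of the norm of the first branch is integrable. Let $g\in G$. Then the following hold for $\mu$-almost every $x$.
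\begin{enumerate}
\item For $x\mapsto bx\bmod1$, with $b\ge2$ an integer: the number $g\cdot x$ is $H_q$-normal for every $q\ge3$.
\item For the Gauss map: the number $g\cdot x$ is $H_q$-normal for every $q\notin\{3,4,6\}$. It is also $H_3$-normal if $g$ is not proportional to a rational matrix.
\item For the Rosen or Veech map of index $q$: the number $g\cdot x$ is $H_{q'}$-normal whenever $K_{q'}\ne K_q$. In particular, it is normal for the regular continued fraction if $q\notin\{3,4,6\}$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1) there are finitely many branches, and they are affine maps defined over $\Q(\sqrt b)$. In (2) and (3), Lemma~\ref{l:height} gives the condition on heights. In (2) we apply the argument to each of the at most two ergodic components of $\mu$ for the square of the Gauss map. The measures are then admissible, and we apply Theorem~\ref{t:normal} with Lemma~\ref{l:independent}.
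\end{proof}

In case (1), positive dimension is the same as positive entropy. For the Gauss map, the integrability condition says that the logarithm of the first partial quotient is integrable.

\begin{lem}\label{l:stable}
Let $f$ be a uniformly expanding piecewise M\"obius map with branches in a lattice $\Gamma$. If $f(E)\subset E$ and $E$ meets only finitely many of the intervals $I_i$, then $E$ is $\Gamma$-stable.
\end{lem}

\begin{proof}
For $x\in E$, the identity \eqref{e:iwasawa} holds with $\xi_j=f^j(x)$. The functions $b$ and $r$ are bounded on $E$. By expansion, there is a $c>0$ such that $b_j-b_i\ge c(j-i)-O(1)$ for $i\le j$. So the $r_j$ are bounded. The points $A_jo$ therefore follow the ray $[o,x)$ at bounded distance and with bounded gaps.

If $\gamma o$ is within $R$ of this ray, then for some $j$ the element $\gamma^{-1}A_j$ lies in a finite set that depends only on $R$. Finally, $\gamma^{-1}\cdot x=\gamma^{-1}A_j\cdot f^j(x)$.
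\end{proof}

Theorem~\ref{t:intersect} and Lemmas~\ref{l:independent} and~\ref{l:stable} give our last result.

\begin{cor}
Let $E_1$ be invariant under the Gauss map, and let $E_2$ be invariant under the Rosen or Veech map of index $q\notin\{3,4,6\}$. Suppose that both sets have bounded partial quotients. Then for every $g\in G$,
\[
\bdim(g\cdot E_1\cap E_2)\le\max\{0,\ \bdim E_1+\bdim E_2-1\}.
\]
The same holds for two Rosen or Veech maps of indices $q$ and $q'$ with $K_q\ne K_{q'}$.
\end{cor}

\end{document}
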